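\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\bs}{\backslash}
\newcommand{\Symp}{\operatorname{Sp}}
\newcommand{\acn}{\operatorname{acn}}
\newcommand{\asn}{\operatorname{asn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Lev}{\mathcal{L}}

\begin{document}

\title[A Lefschetz theorem for modular forms and period maps]{A Lefschetz theorem for Siegel modular forms and period maps}
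\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the common zero set of any $c$ Siegel modular forms of positive weight in the Siegel upper half space of genus $n$ is $(n(n-1)/2-c-1)$-connected. Nothing is assumed at the boundary, so the forms may be cuspidal. This is a special case of a Lefschetz theorem for closed subvarieties of locally symmetric varieties and for proper period maps, in which the classical range drops by the rational rank. We also show that the rational rank bounds the number of independent holomorphic functions on such a space. As applications we bound from below the affine covering number of every closed subvariety of a Siegel modular variety, and the number of modular forms needed to define the reducible locus. The latter bound is attained for $2\leq n\leq 4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset\Symp_n(\Q)$ be an arithmetic subgroup of the symplectic group of genus $n$, let $\H_n$ be the Siegel upper half space, and put $X_\Gamma=\Gamma\bs\H_n$. Given Siegel modular forms $F_1,\dots,F_c$ of positive weights for $\Gamma$, we consider the set
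\begin{align}\label{eq:zero}
Z(F_1,\dots,F_c)=\{\tau\in\H_n\mid\; F_1(\tau)=\dots=F_c(\tau)=0\}.
\end{align}
If $X_\Gamma$ were compact, the Lefschetz hyperplane theorem would describe the topology of this set in low degrees. There are versions of that theorem for quasi-projective varieties, due to Goresky--MacPherson \cite{GM} and Hamm--L\^e \cite{HL}. They either require general position at infinity, or replace the zero set by the trace of a neighborhood of the zero set in a compactification. A cusp form vanishes on the whole Satake boundary, so these results do not describe its zeros in $\H_n$. The classical conclusion does fail for cusp forms. The form $\Delta$ has no zero, Igusa's form $\chi_{10}$ has a disconnected divisor in $\H_2$, and $\chi_{10},\chi_{12}$ have no common zero on this threefold.

Common zeros of cusp forms are central to the work of Bruinier and Raum \cite{BR} on formal Siegel modular forms. They prove that such formal series converge if the affine covering number $\acn(X_\Gamma)$, which is one less than the least number of affine open sets covering $X_\Gamma$, is at most $\dim X_\Gamma-2$. For $2\leq n\leq4$ they verify this by cutting out the reducible locus with a few cusp forms, and then adding cusp forms without common zero on that locus. Convergence has since been proved in every genus $n\geq2$ by Fan \cite{Fa}; see also Pollack \cite{Po}. The geometric question of how far cusp forms can deviate from general position has remained. Atyam \cite{At} proved that $\acn(X_\Gamma)\geq n(n-1)/2$, and equality is expected \cite{BR}.

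We show that this inequality is the case of degree zero of a Lefschetz theorem for arbitrary modular forms. We use the usual conventions: a space is $(-1)$-connected if it is non-empty, and $k$-connectedness is no condition for $k<-1$.

\begin{theorem}\label{thm:siegel}
Let $F_1,\dots,F_c$ be Siegel modular forms of genus $n$ and of positive weights for an arithmetic subgroup, possibly with multiplier systems of absolute value one. Then $Z(F_1,\dots,F_c)$ is $\big(\frac{n(n-1)}{2}-c-1\big)$-connected.
\end{theorem}

For instance, the divisor in $\H_n$ of every such form is simply connected if $n\geq3$, and the closure of the Jacobian locus in $\H_4$ is $4$-connected. The theorem also limits the number of equations of a given locus. The reducible locus $R_n\subset\H_n$, consisting of the period matrices of products of principally polarized abelian varieties, has codimension $n-1$. Yet it requires quadratically many equations.

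\begin{corollary}\label{cor:red}
Let $n\geq2$. If $R_n=Z(F_1,\dots,F_c)$ with $F_j$ as above, then
\[
c\geq\frac{(n-1)(n-2)}{2}+1.
\]
\end{corollary}

For $n=2,3,4$ the bound is $1,2,4$. These are exactly the numbers of equations found by Igusa \cite{Ig1} and by Bruinier and Raum \cite[Section 4.1]{BR}. Hence their descriptions are minimal, and Theorem \ref{thm:siegel} is sharp in these three cases.

The number $n(n-1)/2$ is the dimension of $X_\Gamma$ minus the rational rank of $\Symp_n$, and in this form the theorem holds in much greater generality. Let $G$ be a connected semisimple group over $\Q$ of $\Q$-rank $r$, let $S$ be the symmetric space of $G(\R)$, and let $\Gamma\subset G(\Q)$ be arithmetic. Let $M$ be a complex manifold with a \emph{proper pluriharmonic map}
\begin{align}\label{eq:f}
f:M\to\Gamma\bs S,
\end{align}
see Section \ref{sect:2.4}. The main examples are smooth locally symmetric varieties, with $f$ the identity, and bases of polarized integral variations of Hodge structure with proper period map. Recall that a pair $(Y,Z)$ is $k$-connected if, for $0\leq i\leq k$, every map $(D^i,\partial D^i)\to(Y,Z)$ is homotopic relative to $\partial D^i$ to a map into $Z$.

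\begin{theorem}\label{thm:lef}
Let $M$ be as in \eqref{eq:f}. Let $E$ be a Griffiths positive Hermitian vector bundle of rank $c\geq1$ on $M$, for example a sum of $c$ positive line bundles, and let $s$ be any holomorphic section of $E$. Let $Y\subset M$ be a non-empty closed analytic subset of pure dimension $d$, and put $Z=\{y\in Y\mid s(y)=0\}$.
\begin{itemize}
\item[(i)] If $d\geq r+c$, then $Z$ is non-empty.
\item[(ii)] If $Y\setminus Z$ is smooth, then the pair $(Y,Z)$ is $(d-r-c)$-connected.
\end{itemize}
\end{theorem}

If $r=0$, then $M$ is compact and we recover the classical theorem \cite{AF}, \cite{Bt}, \cite{Gr1}. In general the loss is at most $r$, however $Y$ and $Z$ approach the boundary. Liouville's theorem generalizes in the same way.

\begin{theorem}\label{thm:liou}
Let $M$ be as in \eqref{eq:f}. Any $r+1$ holomorphic functions $h_0,\dots,h_r$ on $M$ satisfy $dh_0\wedge\dots\wedge dh_r=0$. Every closed Stein subspace of $M$ has dimension at most $r$.
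\end{theorem}

As a consequence, Atyam's inequality extends to all subvarieties. It even holds for the affine stratification number $\asn$ of Roth and Vakil \cite{RV}.

\begin{corollary}\label{cor:acn}
Every closed algebraic subvariety $Y$ of a locally symmetric variety $\Gamma\bs S$ of rational rank $r$ satisfies
\[
\acn(Y)\geq\asn(Y)\geq\dim Y-r.
\]
The largest dimension of a closed affine subvariety of a Siegel modular variety of genus $n$ is $n$.
\end{corollary}

The last assertion is a counterpart to the determination of the largest compact subvarieties in \cite{GMST}. We stress that we do not prove the expected upper bound $\acn(X_\Gamma)\leq n(n-1)/2$. Our results concern the opposite inequality and the geometry behind it. What they imply for a covering of the expected size is recorded in Corollary \ref{cor:flat}.

The proofs rest on one construction. We find a smooth exhaustion function on $\Gamma\bs S$ whose pull-back under any pluriharmonic map has non-positive Levi form on a subspace of codimension at most $r$ in every tangent space. The pseudoconcavity of arithmetic quotients goes back to Andreotti--Grauert \cite{AG} and Borel \cite{Bo2}, who look for strictly concave directions. We count the weakly concave directions as well, and let the curvature of $E$ supply the strictness. Our function is built from the canonical polygon of Stuhler \cite{St} and Grayson \cite{Gra}. It is made smooth by means of the convex hull of a Weyl group orbit, a device familiar from Arthur's truncation. The Morse theory follows Andreotti--Frankel \cite{AF} and Bott \cite{Bt}.

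The paper is organized as follows. Section \ref{sect:2} contains the reduction theory and the construction of the exhaustion function. In Section \ref{sect:3} we prove Theorems \ref{thm:lef} and \ref{thm:liou}. Section \ref{sect:4} treats Siegel modular forms, the reducible locus, affine covering numbers, and degenerations of Hodge structure.

\section{Arithmetic quotients}\label{sect:2}

Throughout, $G$, $S$, $\Gamma$ and $r$ are as in the introduction. We fix a minimal parabolic $\Q$-subgroup $P\subset G$ and a maximal $\Q$-split torus $A\subset P$. We choose a base point $o\in S$, with stabilizer $K\subset G(\R)$, such that the Lie algebras of $K$ and $A(\R)$ are orthogonal for the Killing form.

\subsection{Euclidean lattices}

Let $\Lambda$ be a lattice of rank $N$ in a Euclidean space. For a subgroup $\Lambda'\subset\Lambda$ we write $\vol(\Lambda')$ for its covolume in $\Lambda'\otimes\R$, with $\vol(0)=1$. The \emph{canonical polygon} of $\Lambda$ is the lower boundary of the convex hull of the points $(\rk\Lambda',\log\vol\Lambda')$. Let $p_i$ be its height above $i\in\{0,\dots,N\}$. Its slopes and their gaps are
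\[
\sigma_i=p_i-p_{i-1},\qquad\delta_i=\sigma_{i+1}-\sigma_i\geq0.
\]
The following lemma is standard, see \cite{St} and \cite[Section 1]{Gra}.

\begin{lemma}\label{lem:gap}
Suppose that $\delta_i>0$. Then there is a primitive sublattice $\Lambda_i$ of rank $i$ with $\log\vol\Lambda_i=p_i$, and every other primitive sublattice $\Lambda'$ of rank $i$ satisfies $\log\vol\Lambda'\geq p_i+\delta_i$.
\end{lemma}

\begin{proof}
The point $(i,p_i)$ is a vertex of the polygon, which gives $\Lambda_i$. The ranks of $\Lambda'\cap\Lambda_i$ and $\Lambda'+\Lambda_i$ are $i-j$ and $i+j$ for some $j\geq1$. The inequality
\[
\vol(\Lambda'\cap\Lambda_i)\vol(\Lambda'+\Lambda_i)\leq\vol(\Lambda')\vol(\Lambda_i)
\]
and the convexity of the polygon give $\log\vol\Lambda'\geq p_{i-j}+p_{i+j}-p_i\geq p_i+\delta_i$.
\end{proof}

If all lengths change by a factor between $e^{-\varepsilon}$ and $e^\varepsilon$, then each $\log\vol\Lambda'$ and each $p_i$ changes by at most $N\varepsilon$. Hence the $p_i$ depend continuously on the metric. By Lemma \ref{lem:gap}, the sublattice $\Lambda_i$ is locally constant on the open set of metrics with $\delta_i>0$.

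\subsection{Siegel sets}

Choose a faithful representation $V$ of $G$ over $\Q$, of dimension $N$, and a $\Gamma$-stable lattice $\Lambda\subset V$. Choose a $K$-invariant Euclidean norm $\|\cdot\|_o$ on $V_\R$ for which the orthogonal complement $\mathfrak p$ of $\operatorname{Lie}K$ acts by symmetric operators. A point $x=g\cdot o$ of $S$ then determines the norm
\[
\|v\|_x=\|g^{-1}v\|_o,
\]
and thereby continuous $\Gamma$-invariant functions $p_i(x)$, $\sigma_i(x)$, $\delta_i(x)$. Since $G$ is semisimple, $p_N$ is constant.

For a fixed subgroup $\Lambda'\subset\Lambda$ we put
\[
b_{\Lambda'}(x)=\log\vol_x(\Lambda')=\log\|w\|_x,
\]
where $w$ generates the top exterior power of $\Lambda'$. This is a smooth \emph{convex} function on $S$. Indeed, along a geodesic $x=g\exp(tH)\cdot o$ with $H\in\mathfrak p$, the function $\|w\|_x^2$ is a sum of real exponentials in $t$ with non-negative coefficients, and the logarithm of such a sum is convex.

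The polygon may have many more than $r$ vertices. The next lemma shows that the vertices with a large gap are governed by only $r$ functions.

\begin{lemma}\label{lem:rank}
There is a constant $C>0$ with the following property. For every $x\in S$ there are smooth functions $\beta_1,\dots,\beta_r$ on $S$ such that, for each $i$ with $\delta_i(x)>C$, the function $b_{\Lambda_i(x)}$ is a linear combination of $1,\beta_1,\dots,\beta_r$.
\end{lemma}

\begin{proof}
By reduction theory \cite[\S\S12--15]{Bo1} there are a finite set $\Xi\subset G(\Q)$, a compact set $\Omega\subset P(\R)$ and a number $t>0$ such that every $x\in S$ has the form
\[
x=\gamma\xi\omega a\cdot o,\qquad\gamma\in\Gamma,\quad\xi\in\Xi,\quad\omega\in\Omega,
\]
where $a\in A(\R)^0$ satisfies $\alpha(a)\geq t$ for all roots $\alpha$ of $A$ in $\operatorname{Lie}P$. Moreover, the elements $a^{-1}\omega a$ stay in a compact set. All implied constants below are independent of $x$.

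Put $h=\gamma\xi$. The map $h^{-1}$ is an isometry from $\Lambda$, with the norm $\|\cdot\|_x$, to $\xi^{-1}\Lambda$, with the norm
\[
v\mapsto\|a^{-1}\omega^{-1}v\|_o\asymp\|a^{-1}v\|_o .
\]
Fix once and for all a $\Q$-basis $e_1,\dots,e_N$ of $V$ consisting of weight vectors for $A$, with weights $\chi_1,\dots,\chi_N$. Put $\mu_j=-\log\chi_j(a)$, and number the basis so that $\mu_1\leq\dots\leq\mu_N$. The finitely many lattices $\xi^{-1}\Lambda$ are commensurable with $\bigoplus\Z e_j$. A non-zero integral vector in the $i$-th exterior power has a coordinate of absolute value at least $1$. Therefore
\[
p_i(x)=\mu_1+\dots+\mu_i+O(1).
\]
If $U_i$ denotes the span of $e_1,\dots,e_i$, the same estimate holds for $\log\vol_x(\Lambda\cap hU_i)$.

Suppose that $\delta_i(x)>C$, with $C$ large. Lemma \ref{lem:gap} then shows that $\Lambda_i(x)=\Lambda\cap hU_i$. Furthermore $\mu_{i+1}-\mu_i\geq C-O(1)$. In particular $U_i$ is a sum of full weight spaces, so it is stable under the centralizer of $A$. A root vector in $\operatorname{Lie}P$ takes the weight $\chi$ to $\chi\alpha$, and so raises $-\log\chi(a)$ by at most $-\log t$. For large $C$ it therefore preserves $U_i$ as well. Thus $U_i$ is stable under $P$, and
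\begin{align}\label{eq:char}
b_{\Lambda_i(x)}(hq\cdot o)=-\log|\det(q\mid U_i)|+\text{const}\qquad(q\in P(\R)).
\end{align}

The group $P(\R)$ acts transitively on $S$ with compact stabilizers, and the group of $\Q$-rational characters of $P$ has a basis $\psi_1,\dots,\psi_r$. Hence $\beta_\nu(hq\cdot o)=\log|\psi_\nu(q)|$ defines smooth functions on $S$. By \eqref{eq:char} they have the required property.
\end{proof}

\subsection{An exhaustion function}

The function $p_i$ need not be smooth where $\delta_i=0$, and Lemma \ref{lem:rank} says nothing about small gaps. We therefore use a function of the slopes which ignores small gaps.

\begin{lemma}\label{lem:perm}
There is a smooth proper function $F:\R^N\to\R_{\geq0}$ such that, for all $i$ and $j$,
\begin{align}\label{eq:mono}
u_i\leq u_j+C+1\quad\Longrightarrow\quad\partial_iF(u)\leq\partial_jF(u).
\end{align}
In particular, $\partial_iF(u)=\partial_jF(u)$ if $|u_i-u_j|\leq C+1$.
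\end{lemma}

\begin{proof}
Put $T=C+3$, and let $\Pi$ be the convex hull of the permutations of $(T,2T,\dots,NT)$. The function $F_0(u)=\frac12\operatorname{dist}(u,\Pi)^2$ is proper and of class $C^1$. Its gradient is $\eta=u-\pi$, where $\pi$ is the point of $\Pi$ nearest to $u$.

Suppose that $\eta_i>\eta_j$. The point $\pi$ maximizes $\langle\eta,\cdot\rangle$ on $\Pi$, so it is a convex combination of vertices $v$ that maximize this linear form. Such a vertex has $v_i-v_j\geq T$, since otherwise exchanging these two coordinates would increase $\langle\eta,v\rangle$. Hence $\pi_i-\pi_j\geq T$, and $u_i-u_j>T$. In other words, $u_i\leq u_j+T$ implies $\partial_iF_0(u)\leq\partial_jF_0(u)$. We obtain $F$ by convolving $F_0$ with a smooth probability density supported in $[-1,1]^N$.
\end{proof}

We now define a $\Gamma$-invariant function on $S$ by
\begin{align}\label{eq:rho}
\rho(x)=F(\sigma_1(x),\dots,\sigma_N(x)).
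\end{align}

\begin{proposition}\label{prop:rho}
The function $\rho$ is smooth on $S$ and proper on $\Gamma\bs S$. Near any point it can be written as
\[
\rho=\Phi(b_1,\dots,b_l),
\]
where $\Phi$ is smooth with non-positive partial derivatives, and $b_1,\dots,b_l$ are smooth convex functions which span a space of dimension at most $r$ modulo constants.
\end{proposition}

\begin{proof}
If $\rho(x)$ is bounded, so are the slopes $\sigma_i(x)$, and hence the numbers $\mu_j$ in the proof of Lemma \ref{lem:rank}. As $V$ is faithful, $a$ stays in a compact set. This proves properness.

Regard $F$ as a function $\Phi$ of independent variables $p_1,\dots,p_{N-1}$ through $\sigma_i=p_i-p_{i-1}$, with $p_0$ and $p_N$ fixed. Then
\[
\partial\Phi/\partial p_i=\partial_iF-\partial_{i+1}F.
\]
Fix $x_0\in S$ and let $I=\{i\mid\delta_i(x_0)>C\}$. By \eqref{eq:mono}, in a neighborhood of $(p_1(x_0),\dots,p_{N-1}(x_0))$ this derivative is non-positive for all $i$ and zero for $i\notin I$. Thus $\Phi$ depends there only on the $p_i$ with $i\in I$. For such $i$ and for $x$ near $x_0$ we have $p_i(x)=b_{\Lambda_i(x_0)}(x)$, because $\Lambda_i$ is locally constant. The assertion follows from Lemma \ref{lem:rank}.
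\end{proof}

\subsection{Pluriharmonic maps}\label{sect:2.4}

A smooth map from a complex manifold to $S$ is \emph{pluriharmonic} if its restriction to every holomorphic disc is harmonic. A map to $\Gamma\bs S$ is called pluriharmonic if it lifts locally to such a map. This property is preserved under precomposition with holomorphic maps. Since a convex function pulls back to a subharmonic function under a harmonic map, it pulls back to a plurisubharmonic function under a pluriharmonic map. This is the only consequence of pluriharmonicity that we need.

\begin{example}\label{ex:maps}
1. If $S$ is Hermitian, its metric is K\"ahler, and every holomorphic map to $S$ is pluriharmonic. So for torsion-free $\Gamma$ we may take $M=\Gamma\bs S$ in \eqref{eq:f}.

2. Let $\mathcal D$ be a period domain or Mumford--Tate domain for $G$. The projection $\mathcal D\to S$ is proper, and its composition with a horizontal holomorphic map is pluriharmonic, see \cite{CT}. So a proper period map $M\to\Gamma\bs\mathcal D$ gives a map as in \eqref{eq:f}.
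\end{example}

For a real $C^2$ function $\varphi$ on a complex manifold we denote the Levi form by
\[
\Lev(\varphi)(v)=\sum_{j,k}\frac{\partial^2\varphi}{\partial z_j\partial\bar z_k}v_j\bar v_k.
\]

\begin{proposition}\label{prop:levi}
Let $M$ be as in \eqref{eq:f}, and put $\varrho=\rho\circ f$. Then $\varrho:M\to\R_{\geq0}$ is smooth and proper. For every $y\in M$ there is a complex subspace $H_y\subset T_yM$ of codimension at most $r$ with
\begin{align}\label{eq:levi}
\partial\varrho|_{H_y}=0,\qquad\Lev(\varrho)|_{H_y}\leq0.
\end{align}
The relations \eqref{eq:levi} also hold for $\chi\circ\varrho$, for every smooth increasing function $\chi$.
\end{proposition}

\begin{proof}
Let $\tilde f$ be a local lift of $f$ at $y$. With the notation of Proposition \ref{prop:rho}, the functions $u_i=b_i\circ\tilde f$ are plurisubharmonic, and the forms $\partial u_i$ span a space of dimension at most $r$ at $y$. Let $H_y$ be their common kernel. For $v\in H_y$ the chain rule gives
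\[
\partial\varrho(v)=0,\qquad\Lev(\varrho)(v)=\sum_i\partial_i\Phi\cdot\Lev(u_i)(v)\leq0.
\]
Finally, $\Lev(\chi\circ\varrho)=\chi'(\varrho)\Lev(\varrho)+\chi''(\varrho)|\partial\varrho|^2$.
\end{proof}

Since $\varrho$ is proper, $\chi\circ\varrho$ can be made to exceed any given continuous function on a closed subset of $M$. This is why no growth conditions occur in our theorems.

\section{Zeros of holomorphic sections}\label{sect:3}

In this section $M$ is as in \eqref{eq:f}, and $\varrho$ and $H_y$ are as in Proposition \ref{prop:levi}.

\subsection{Existence of zeros}

Let $E$, $s$, $Y$ and $Z$ be as in Theorem \ref{thm:lef}, and let $\nabla$ and $\Theta$ be the Chern connection of $E$ and its curvature. Griffiths positivity means that $\langle\Theta(v,\bar v)e,e\rangle>0$ for all non-zero $v$ and $e$. Where $s\neq0$, the function $\varphi=\log\|s\|^2$ satisfies
\[
\Lev(\varphi)(v)=-\frac{\langle\Theta(v,\bar v)s,s\rangle}{\|s\|^2}+\frac{\|\nabla_vs\|^2\|s\|^2-|\langle\nabla_vs,s\rangle|^2}{\|s\|^4}.
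\]
The second term vanishes if $\nabla_vs\in\C s$, which amounts to $c-1$ linear conditions on $v$. Hence at each such point
\begin{align}\label{eq:neg}
\text{$\Lev(\varphi)$ is negative definite on a subspace of codimension at most $c-1$.}
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:lef} (i)]
Suppose that $Z$ is empty. Choose a smooth increasing $\chi$ such that $\psi=\varphi+\chi\circ\varrho$ satisfies $\psi\geq\varrho$ on $Y$. Then $\psi|_Y$ attains its minimum at some point $y$. By \eqref{eq:levi} and \eqref{eq:neg}, the form $\Lev(\psi)$ is negative definite on a subspace of $T_yM$ of codimension at most $r+c-1$. Let $\Sigma$ be a small complex submanifold through $y$ with this tangent space. Then $-\psi$ is strictly plurisubharmonic on $\Sigma$.

Since $d\geq r+c$, the set $\Sigma\cap Y$ has positive dimension at $y$. So there is a non-constant holomorphic disc in $\Sigma\cap Y$ centered at $y$. On this disc $-\psi$ is subharmonic and has a maximum at the center, hence is constant. But it is strictly subharmonic wherever the disc is immersed, a contradiction.
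\end{proof}

\subsection{The Lefschetz theorem}

We need two standard facts. The first is the index estimate of Andreotti--Frankel and Bott.

\begin{lemma}\label{lem:index}
Let $y$ be a critical point of a real $C^2$ function $\psi$ on a complex manifold. If $\Lev(\psi)$ is negative definite on a complex subspace $W$ of dimension $k$ of the tangent space at $y$, then the real Hessian of $\psi$ has index at least $k$ on $W$.
\end{lemma}

\begin{proof}
Otherwise the Hessian is positive semidefinite on a real subspace $W'\subset W$ of real dimension greater than $k$. Then there is a vector $v\neq0$ with $v,iv\in W'$. But the sum of the values of the Hessian at $v$ and $iv$ is $4\Lev(\psi)(v)<0$.
\end{proof}

The second fact is Morse theory on a manifold $B$ with boundary, see \cite[Part I]{GM} or \cite{La}. A function $g$ on $B$ is a Morse function if $dg$ has no zero on $\partial B$ and the critical points of $g$ and of $g|_{\partial B}$ are non-degenerate. This is a dense condition in the $C^2$ topology. Suppose that $\{g\geq a\}$ is compact and that $a$ is a regular value of $g$ and $g|_{\partial B}$. Then, up to homotopy, $B$ arises from $\{g\leq a\}$ by attaching
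\begin{itemize}
\item[(a)] one cell for each critical point of $g$ in $\{g>a\}$, and
\item[(b)] one cell for each critical point of $g|_{\partial B}$ in $\{g>a\}$ at which $g$ increases in the inward direction.
\end{itemize}
The dimension of the cell is the index of $g$, respectively of $g|_{\partial B}$. The other critical points of $g|_{\partial B}$ do not change the homotopy type.

\begin{proof}[Proof of Theorem \ref{thm:lef} (ii)]
Let $\kappa:(D^i,\partial D^i)\to(Y,Z)$ be a map, where $0\leq i\leq d-r-c$. The pair $(Y,Z)$ can be triangulated \cite{Lo}, so $Z$ is a strong deformation retract of an open neighborhood $U\subset Y$. It suffices to deform $\kappa$ into $U$ relative to $\partial D^i$.

By Sard's theorem we can choose a regular value $t$ of $\varrho|_{Y\setminus Z}$ such that the compact set $Y_t=\{y\in Y\mid\varrho(y)\leq t\}$ contains the image of $\kappa$. Then $B=Y_t\setminus Z$ is a manifold with boundary, and the superlevel sets of $\varphi=\log\|s\|^2$ in $B$ are compact. Since $Y_t\setminus U$ is compact, there is an $a_0\in\R$ with $\{y\in B\mid\varphi(y)\leq a_0+2\}\subset U$.

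Let $g$ be a compactly supported perturbation of $\varphi$ on $Y\setminus Z$, with $|g-\varphi|<1$, which is a Morse function on $B$ in a neighborhood of $B\cap\{g\geq a_0\}$. Condition \eqref{eq:neg} is open. So if the perturbation is small enough in $C^2$, then at each $y\in B$ the form $\Lev(g)$ is negative definite on a subspace $W_y\subset T_yY$ of dimension at least $d-c+1$. Choose a regular value $a\in(a_0,a_0+1)$ of $g$ and $g|_{\partial B}$.

By Lemma \ref{lem:index}, the cells of type (a) have dimension at least $d-c+1$. Let $y$ be a point of type (b). The inward direction is that of decreasing $\varrho$. Hence
\[
dg=-\lambda\,d\varrho\quad\text{on $T_yY$, with $\lambda>0$.}
\]
Thus $y$ is a critical point of $\psi=g+\lambda\varrho$ on $Y\setminus Z$. As $\varrho$ is constant on $\partial B$, the Hessian of $g|_{\partial B}$ is the restriction of the Hessian of $\psi$ to $T_y\partial B$. Consider the complex subspace $W=W_y\cap H_y$, of dimension at least $d-c+1-r$. By \eqref{eq:levi} it lies in $T_y\partial B$, and because $\lambda>0$, the form
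\[
\Lev(\psi)=\Lev(g)+\lambda\Lev(\varrho)
\]
is negative definite on it. Lemma \ref{lem:index} shows that the cells of type (b) have dimension at least $d-r-c+1$.

Consequently $Y_t$ arises from $(Z\cap Y_t)\cup\{y\in B\mid g(y)\leq a\}$ by attaching cells of dimension greater than $i$. So $\kappa$ can be deformed into this subset relative to $\partial D^i$. The subset is contained in $U$, which completes the proof.
\end{proof}

\subsection{Holomorphic functions}

\begin{proof}[Proof of Theorem \ref{thm:liou}]
We may assume that $M$ is connected. Suppose that the map $h=(h_0,\dots,h_r):M\to\C^{r+1}$ is a submersion at some point. Its critical set is a countable union of complex submanifolds, on each of which $h$ has constant rank at most $r$. The set of critical values is therefore contained in a countable union of locally closed complex submanifolds of positive codimension. By Josefson's theorem \cite{Jo} there is a plurisubharmonic function $u\not\equiv-\infty$ on $\C^{r+1}$ which is $-\infty$ at all critical values. Let $u_1\geq u_2\geq\cdots$ be smooth plurisubharmonic functions decreasing to $u$, and put
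\[
\psi_\nu=u_\nu\circ h+\|h\|^2-\chi\circ\varrho.
\]
Here the smooth increasing function $\chi$ is chosen so that $\psi_1\leq-\varrho$. Then each $\psi_\nu$ attains its maximum at a point $y_\nu$.

The image of $h$ has interior points, so $u\circ h$ is finite somewhere. Hence the values $\psi_\nu(y_\nu)$ are bounded below. It follows that the $y_\nu$ lie in a compact set and that $u_\nu(h(y_\nu))\geq-C'$ for some constant $C'$. Pass to a subsequence converging to a point $y$. For fixed $\mu$ and all $\nu\geq\mu$ we have $u_\mu(h(y_\nu))\geq-C'$, so $u_\mu(h(y))\geq-C'$. Thus $u(h(y))>-\infty$. Therefore $h$ is a submersion at $y$, and hence at some $y_\nu$.

At this maximum we have $\Lev(\psi_\nu)\leq0$. For $v\in H_{y_\nu}$, Proposition \ref{prop:levi} gives
\[
0\geq\Lev(\psi_\nu)(v)\geq\|dh(v)\|^2.
\]
So $H_{y_\nu}$, which has codimension at most $r$, lies in the kernel of $dh$, which has codimension $r+1$. This contradiction proves the first assertion.

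Let $Y\subset M$ be a closed irreducible Stein subspace, and let $\tilde Y\to Y$ be a resolution of singularities. The map $\tilde Y\to\Gamma\bs S$ is proper and pluriharmonic, and $\tilde Y$ carries $\dim Y$ holomorphic functions whose differentials are independent at some point. The first assertion, applied to $\tilde Y$, gives $\dim Y\leq r$.
\end{proof}

\begin{remark}
The number $r$ cannot be lowered in Theorem \ref{thm:lef} or in Theorem \ref{thm:liou}. A product of $r$ open modular curves has rational rank $r$. It is affine of dimension $r$, and $\Delta(\tau_1)\cdots\Delta(\tau_r)$ is a section of a positive line bundle without zeros.
\end{remark}

\section{Applications}\label{sect:4}

\subsection{Siegel modular forms}

We write $m=n(n-1)/2$. The group $\Symp_n$ has $\Q$-rank $n$, so $m=\dim\H_n-r$.

\begin{proof}[Proof of Theorem \ref{thm:siegel}]
Passing to a subgroup of finite index does not change the set \eqref{eq:zero}, so we may assume that $\Gamma$ is torsion-free. A modular form of weight $k>0$ is a section of a line bundle on $X_\Gamma$ with the Petersson metric $\|F\|^2=|F(\tau)|^2\det(\operatorname{Im}\tau)^k$. This metric has positive curvature, since $-\log\det\operatorname{Im}\tau$ is strictly plurisubharmonic. We apply Theorem \ref{thm:lef} to $Y=M=X_\Gamma$ and $s=(F_1,\dots,F_c)$, and find that $(X_\Gamma,Z)$ is $(m-c)$-connected. By lifting homotopies, so is the pair $(\H_n,Z(F_1,\dots,F_c))$. As $\H_n$ is contractible, the exact homotopy sequence gives the assertion.
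\end{proof}

The proof shows that, for torsion-free $\Gamma$, restriction from $X_\Gamma$ to the zero set is bijective on cohomology in degrees below $m-c$ and injective in degree $m-c$, with arbitrary local coefficients. Likewise, Theorem \ref{thm:lef} (i) gives the following.

\begin{corollary}
Any $c\geq1$ Siegel modular forms of positive weights have a common zero on every closed analytic subvariety of $X_\Gamma$ of dimension at least $n+c$.
\end{corollary}

\begin{example}
1. The common zero set in $\H_n$ of any $c$ theta constants is $(m-c-1)$-connected. For $n=3$ and $c=1$ we find that the divisor of an even theta constant is simply connected. The topology of the hyperelliptic locus was studied by Hain \cite{Ha}, and this special case should be compared with the simple connectivity theorem of Brendle, Margalit and Putman \cite{BMP}.

2. The closure of the Jacobian locus in $\H_4$ is the zero set of the Schottky form \cite{Ig2}. It is therefore $4$-connected.

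3. The same proof applies to any Hermitian domain. An orthogonal group of signature $(l,2)$ over $\Q$ has rational rank at most $2$. So for $l\geq3$ the zero set in the period domain of any holomorphic modular form of positive weight, for instance of a Borcherds product, is $(l-4)$-connected.
\end{example}

\subsection{The reducible locus}

Let $n\geq2$. By a \emph{decomposition} we mean an unordered collection $\mathbf d=\{L_1,\dots,L_j\}$, with $j\geq2$, of non-zero pairwise orthogonal sublattices whose direct sum is the symplectic lattice $\Z^{2n}$. We write $\rk L_\nu=2n_\nu$. Decompositions are partially ordered by refinement. Let $\mathcal P_n$ be the simplicial complex of chains in this partially ordered set. It has dimension $n-2$. Van der Kallen and Looijenga \cite{KL} proved that it is spherical and related it to the reducible locus. We need only the following simpler statement.

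\begin{lemma}\label{lem:red}
The reducible locus $R_n$ is homotopy equivalent to $\mathcal P_n$, and it is not $(n-2)$-connected.
\end{lemma}

\begin{proof}
Let $\H_{\mathbf d}\subset\H_n$ be the set of complex structures that preserve every $L_\nu\otimes\R$. It is isomorphic to $\prod_\nu\H_{n_\nu}$, hence contractible. These closed analytic sets form a locally finite covering of $R_n$, and $\H_{\mathbf d}\subset\H_{\mathbf d'}$ if and only if $\mathbf d$ refines $\mathbf d'$. A principally polarized abelian variety is the product of a unique set of indecomposable principally polarized subvarieties \cite[\S3]{CG}. So if $\H_{\mathbf d}\cap\H_{\mathbf d'}$ is non-empty, it equals $\H_{\mathbf d''}$, where $\mathbf d''$ consists of the non-zero intersections of members of $\mathbf d$ and $\mathbf d'$. The first assertion now follows from the nerve theorem.

Suppose that $\mathcal P_n$ is $(n-2)$-connected. Since its dimension is $n-2$, it is contractible. Let $\Gamma\subset\Symp_n(\Z)$ be torsion-free of finite index. By \cite[Proposition 11]{Se}, its cohomological dimension satisfies
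\[
\operatorname{cd}\Gamma\leq\max_\varsigma\,(\dim\varsigma+\operatorname{cd}\Gamma_\varsigma),
\]
where $\varsigma$ runs through the simplices of $\mathcal P_n$ and $\Gamma_\varsigma$ is the stabilizer. By the theorem of Borel and Serre \cite{BS} we have $\operatorname{cd}\Gamma=n^2$. If the finest member of $\varsigma$ is $\{L_1,\dots,L_j\}$, then $\dim\varsigma\leq j-2$, and $\Gamma_\varsigma$ is commensurable with $\prod_\nu\Symp_{n_\nu}(\Z)$. Hence
\[
\dim\varsigma+\operatorname{cd}\Gamma_\varsigma\leq j-2+\sum_\nu n_\nu^2\leq j-2+n^2-j(j-1)<n^2,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:red}]
Theorem \ref{thm:siegel} and Lemma \ref{lem:red} give $m-c-1\leq n-3$. This means that $c\geq m-n+2=\frac12(n-1)(n-2)+1$.
\end{proof}

\begin{remark}
For $(n,c)=(2,1)$, $(3,2)$ and $(4,4)$ the locus $R_n$ is the zero set of $c$ cusp forms, see \cite{Ig1} and \cite[Section 4.1]{BR}. In these cases $m-c-1=n-3$. By Lemma \ref{lem:red}, the connectivity asserted in Theorem \ref{thm:siegel} is then exact.
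\end{remark}

\subsection{Affine covering numbers}

An affine stratification of length $a$ of a variety $Y$ gives a chain of closed subsets
\begin{align}\label{eq:strat}
Y=Y_0\supset Y_1\supset\dots\supset Y_{a+1}=\emptyset
\end{align}
in which every $Y_j\setminus Y_{j+1}$ is affine. The least length of an affine stratification is $\asn(Y)$, and $\asn(Y)\leq\acn(Y)$, see \cite{RV}.

\begin{proof}[Proof of Corollary \ref{cor:acn}]
Finite morphisms are affine, so we may pass to a torsion-free subgroup of finite index in $\Gamma$. Let $d=\dim Y$, and consider a chain as in \eqref{eq:strat}. Let $j$ be maximal such that $Y_j$ contains a non-empty irreducible closed subset $W$ of dimension at least $d-j$. By maximality, $W\not\subset Y_{j+1}$. Thus $W\setminus Y_{j+1}$ is a dense affine open subset of $W$. Its complement is empty or of pure codimension one, and the second case is excluded by the maximality of $j$. So $W$ is affine. Theorem \ref{thm:liou} gives $d-a\leq\dim W\leq r$.

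In the Siegel case, the diagonal $\H_1^n\subset\H_n$ induces a finite morphism from a product of $n$ open modular curves to $X_\Gamma$. Its image is closed, of dimension $n$, and affine by Chevalley's theorem.
\end{proof}

We can also describe the coverings of the size expected in \cite{BR}, whenever they exist. For $n\leq3$ they do, by \cite[Section 4.1]{BR}.

\begin{corollary}\label{cor:flat}
Let $\Gamma\subset\Symp_n(\Q)$ be torsion-free and arithmetic. Let $F_0,\dots,F_m$ be cusp forms of the same positive integral weight without common zero on $\H_n$. Then the morphism
\[
(F_0:\dots:F_m):X_\Gamma\to\mathbb P^m
\]
is flat and surjective, and its fibers are affine of pure dimension $n$.
\end{corollary}

\begin{proof}
The locus in $X_\Gamma$ where a cusp form does not vanish is affine, since it is the complement of an ample divisor in the Satake compactification. So the fibers are affine. Their components have dimension at least $\dim X_\Gamma-m=n$, and at most $n$ by Theorem \ref{thm:liou}. Each fiber is the zero set of $m$ modular forms, hence non-empty by Theorem \ref{thm:siegel}. A morphism of smooth varieties whose fibers all have the expected dimension is flat.
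\end{proof}

\subsection{The case of period maps}

Let $\bar Y$ be a smooth connected projective variety, let $D\subset\bar Y$ be a simple normal crossing divisor, and let $Y=\bar Y\setminus D$ carry a polarized integral variation of Hodge structure. We assume that, after a finite \'etale cover of $Y$, its period map takes values in $\Gamma\bs\mathcal D$ as in Example \ref{ex:maps}, for a group $G$ of $\Q$-rank $r$ acting faithfully on the underlying rational vector space. For a family of abelian varieties of dimension $n$ one may take $r=n$. For a family of polarized K3 surfaces or hyperk\"ahler manifolds one may take $r\leq2$.

\begin{corollary}\label{cor:degen}
Suppose that $Y$ carries $r+1$ holomorphic functions whose differentials are independent at some point. This holds, for example, if $Y$ is affine or Stein and $\dim Y>r$. Then the local monodromy around some component of $D$ has finite order.
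\end{corollary}

\begin{proof}
If all these local monodromies have infinite order, the period map is proper by a theorem of Griffiths \cite[\S9]{Gr2}. This remains true on a finite \'etale cover, contradicting Theorem \ref{thm:liou}.
\end{proof}

In particular, a polarized abelian scheme of relative dimension $n$ over a smooth affine complex variety of dimension greater than $n$ has potentially good reduction along some boundary divisor of every projective simple normal crossing compactification.

\end{document}
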